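\documentclass[11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage{hyperref}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\IF}{\mathrm{IF}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\restr}{\mathord{\upharpoonright}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Embeddability into $\ell_1$]
{Embeddability into $\ell_1$ Is Not a Borel Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the separable Banach spaces isomorphic to a subspace of
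$\ell_1$ form a complete analytic class, even within the subspaces of
$L_1$. Hence neither a coanalytic condition nor an analytic list of
forbidden subspaces can characterize the subspaces of $L_1$ that embed
into $\ell_1$. We also exhibit a subspace of $L_1$ that has the
Radon--Nikod\'ym property, the strong Schur property and a monotone
finite-dimensional decomposition, but does not embed into $\ell_1$.
The same conclusions hold for bi-Lipschitz embeddings. The main tools
are a continuous family of norms indexed by trees and an exact formula
for the $\ell_1$-distortion of a subspace of $\ell_1(\ell_2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a separable real Banach space. We write $c_1(X)$ for the
infimum of $\norm{J}\norm{J^{-1}}$ over all isomorphic embeddings
$J\colon X\to\ell_1$, with $c_1(X)=\infty$ if there is none. Classes of
spaces are regarded as subsets of the standard Borel space $\SB$ of
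closed subspaces of $C[0,1]$; see \cite{bossard}.

For $1<p<\infty$, it is known which subspaces of $L_p$ embed into
$\ell_p$. For $p>2$, Johnson and Odell proved that they are the
subspaces containing no copy of $\ell_2$ \cite{johnson-odell}. For
$p<2$, Johnson proved that they are the subspaces in which, for some
constant $C$, every normalized weakly null sequence has a subsequence
$C$-equivalent to the unit vector basis of $\ell_p$ \cite{johnson}.

No such criterion has been found for $p=1$. The counterpart of
Johnson's condition is the \emph{strong Schur property}. A space has
this property with constant $C$ if, for every $\delta>0$, every
$\delta$-separated sequence in its unit ball has a subsequence $(x_k)$
satisfying
\[
 \norm[\Big]{\sum_k c_kx_k}\geq\frac{\delta}{C}\sum_k|c_k|
\]
for all finitely supported scalar sequences $(c_k)$. Bourgain and
Rosenthal constructed a subspace of $L_1$ that has the strong Schur
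property but fails the Radon--Nikod\'ym property, and therefore does not
embed into $\ell_1$ \cite{bourgain-rosenthal}. The question whether the
two properties together suffice is usually attributed to Rosenthal.
Godefroy, Kalton and Li settled an almost isometric version of the
characterization problem, for spaces with the approximation property
and embeddings onto weak$^*$-closed subspaces \cite{gkl}.

Descriptive set theory can test whether a simple criterion exists; see
Godefroy's survey \cite{godefroy}. Embeddability into a fixed space is
an analytic condition, whereas the absence of a given subspace is
coanalytic. By Souslin's theorem, a coanalytic criterion for
embeddability makes the class Borel. This is what happens for $\ell_p$
with $p>2$. In the other direction, Kurka proved that embeddability into
$c_0$ is complete analytic \cite{kurka-tsirelson}, and that the
isomorphism class of $c_0$ is not Borel \cite{kurka-c0}. We know of no
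earlier determination of the complexity of embeddability into $\ell_1$,
and of no earlier answer to Rosenthal's question.

We settle both problems. The first theorem gives the exact complexity.

\begin{theorem}\label{thm:main}
Each of the following classes is complete analytic, and hence not Borel.
\begin{enumerate}[label=\textup{(A\arabic*)},ref=\textup{(A\arabic*)}]
\item\label{A1} The separable Banach spaces that embed isomorphically
into $\ell_1$.
\item\label{A2} The closed subspaces of $L_1$ that embed isomorphically
into $\ell_1$.
\item\label{A3} The complete separable metric spaces that admit a
bi-Lipschitz embedding into $\ell_1$.
\end{enumerate}
\end{theorem}

All three assertions come from one family of spaces. It lies in
$\ell_1(\ell_2)$, which is isometric to a subspace of $L_1$. Let $\Tr$
be the space of trees on $\omega$.

\begin{theorem}\label{thm:family}
Let $\eps>0$. There is a Borel family $(X_T)_{T\in\Tr}$ of closed
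subspaces of $\ell_1(\ell_2)$ such that, for every $T$, the following
conditions are equivalent.
\begin{enumerate}[label=\textup{(T\arabic*)},ref=\textup{(T\arabic*)}]
\item\label{T1} $T$ has an infinite branch.
\item\label{T2} $c_1(X_T)\leq1+\eps$.
\item\label{T3} $X_T$ admits a bi-Lipschitz embedding into $\ell_1$.
\item\label{T4} $X_T$ embeds isomorphically into some $\ell_1$-sum of
finite-dimensional spaces.
\end{enumerate}
\end{theorem}

The usual necessary conditions hold throughout the family. Recall from
\cite{jlps} the modulus of asymptotic uniform convexity
\[
 \bar\delta_X(\tau)=\inf_{x\in S_X}\ \sup_{Y}\ \inf_{z\in S_Y}
 \norm{x+\tau z}-1,
\]
where $Y$ ranges over the closed subspaces of finite codimension. For
$\ell_1$ this modulus equals $\tau$, and the infimum of the strong Schur
constants is $2$.

\begin{theorem}\label{thm:geometry}
Every space $X_T$ in Theorem~\ref{thm:family} has the following
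properties.
\begin{enumerate}[label=\textup{(G\arabic*)},ref=\textup{(G\arabic*)}]
\item\label{G1} It has the Radon--Nikod\'ym property and a monotone
finite-dimensional decomposition.
\item\label{G2} It has the strong Schur property with every constant
$C>2(1+\eps)$.
\item\label{G3} It satisfies $\bar\delta_{X_T}(\tau)\geq\tau/(1+\eps)$
for every $\tau>0$.
\end{enumerate}
In particular, some subspace of $L_1$ with the Radon--Nikod\'ym and
strong Schur properties does not embed into $\ell_1$.
\end{theorem}

Adding further coanalytic conditions, or forbidding further subspaces,
does not repair the criterion.

\begin{theorem}\label{thm:no-criterion}
Let $(X_T)$ be the family in Theorem~\ref{thm:family}.
\begin{enumerate}[label=\textup{(N\arabic*)},ref=\textup{(N\arabic*)}]
\item\label{N1} Let $\mathcal P\subseteq\SB$ be a coanalytic class
containing every space that embeds into $\ell_1$. Then $\mathcal P$
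contains some $X_T$ that does not embed into $\ell_1$.
\item\label{N2} Let $\mathcal Q$ be an analytic class of complete
separable metric spaces, none of which admits a bi-Lipschitz embedding
into $\ell_1$. Then some $X_T$ does not embed into $\ell_1$ and yet
contains no bi-Lipschitz copy of any member of $\mathcal Q$.
\end{enumerate}
\end{theorem}

Inside $\ell_1(\ell_2)$ there is nevertheless an exact criterion, which
quantifies over an infinite sequence of integers. For
$\alpha\in\omega^\omega$, let $P_\alpha$ be the projection that keeps
the first $\alpha(i)$ coordinates of the $i$th copy of $\ell_2$.

\begin{theorem}\label{thm:formula}
Every nonzero closed subspace $X$ of $\ell_1(\ell_2)$ satisfies
\[
 \frac1{c_1(X)}=\sup_{\alpha\in\omega^\omega}\ \inf_{x\in S_X}
 \norm{P_\alpha x}.
\]
\end{theorem}

We follow Ishiki \cite[Section~3]{ishiki} in using a continuous family
indexed by trees. He
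attaches countably many isolated points $v_s$ to points $\widehat s$ of
a fixed metric space, at heights $w_T(s)$ that depend continuously on a
tree $T$. Distinct attached points are then at distance
\begin{equation}\label{eq:ishiki}
 w_T(s)+\rho(\widehat s,\widehat t\,)+w_T(t),
\end{equation}
and the resulting metric generates the prescribed topology exactly when
$T$ is well-founded.

Our spaces have a similar form. To each vector $v$ in a countable subset of
$\ell_1(\ell_2)$ we attach a new $\ell_1$-coordinate, at a height
depending on $T$. The space $X_T$ is spanned by the raised vectors. An
infinite branch selects a projection $P_\alpha$ such that the new
coordinates control everything that $P_\alpha$ discards. If there is no
branch, then every $P_\alpha$ annihilates large vectors of arbitrarily
small height. An averaging argument then excludes all embeddings into
$\ell_1$.

A branch thus produces the desired property here, while in \cite{ishiki}
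it destroys it, and our heights are defined differently. They come from
compact families of finite sets, which Kurka also uses to define norms
in \cite{kurka-tsirelson}. The convexity step is a form of Pt\'ak's
lemma \cite{ptak}. Small $\ell_1$-coordinates are added to vectors of
$L_1$ in the examples of Johnson and Lindenstrauss
\cite{johnson-lindenstrauss}. That conditions on trees of vectors can be
stronger than conditions on sequences was shown by Odell and
Schlumprecht \cite{odell-schlumprecht}.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes the notation and states the background
results. Section~\ref{sec:trees} constructs the spaces $X_T$, and
Section~\ref{sec:distortion} proves Theorem~\ref{thm:formula}. These are
combined in Section~\ref{sec:main} to prove Theorems~\ref{thm:main},
\ref{thm:family} and~\ref{thm:no-criterion}. Section~\ref{sec:geometry}
proves Theorem~\ref{thm:geometry}.

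\medskip
\noindent\textbf{Conventions and notation.}
Scalars are real, and $L_1=L_1[0,1]$. Unless it is called bi-Lipschitz,
an embedding is a linear isomorphic embedding. The closed unit ball and
unit sphere of $X$ are $B_X$ and $S_X$. We put
$\omega=\{0,1,2,\ldots\}$, and intervals of indices consist of integers.
Convex combinations are finite, and $1/\infty=0$.

\section{Preliminaries}\label{sec:prelim}

We describe the ambient space first, and then the results from Banach
space theory and descriptive set theory that will be used.

\subsection{The ambient space}

Let $H=\ell_1(\ell_2)$ be the space of arrays $y\colon\omega^2\to\mathbb R$
with
\[
 \norm{y}=\sum_{i}\Bigl(\sum_{t}y(i,t)^2\Bigr)^{1/2}<\infty.
\]
We call $i$ the \emph{row} and $t$ the \emph{column}, and denote the
unit vectors by $e_{i,t}$. For $A\subseteq\omega^2$, put
$P_Ay=y\cdot1_A$. Thus $P_\alpha$ corresponds to the set
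$\{(i,t)\mid t<\alpha(i)\}$. Let $Q_n$ be the projection corresponding
to $\{(i,t)\mid i\geq n\}$.

Let $V$ be a countably infinite set, to be specified in
Section~\ref{sec:trees}, and put
\[
 Z=H\oplus_1\ell_1(V).
\]
The unit vectors of $\ell_1(V)$ are denoted by $e_v$. The norm of $Z$ is
monotone in the absolute values of the coordinates. The rows of $H$ and
the coordinate axes of $\ell_1(V)$ are called the \emph{blocks} of $Z$.
They are Hilbert spaces, and $Z$ is their $\ell_1$-sum. Hence $Z$ is a
separable dual space and is isometric to a subspace of $H$.

Independent Gaussian variables span an isometric copy of $\ell_2$ in
$L_1$. Therefore $H$ is isometric to a subspace of $L_1$. Approximation
by simple functions also gives $c_1(\ell_2^n)=1$ for every $n\geq1$.

For $\alpha\in\omega^\omega$, define a seminorm on $Z$ by
\[
 \norm{(y,a)}_\alpha=\norm{P_\alpha y}+\norm{a}.
\]
For a nonzero closed subspace $X$ of $Z$, put
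\begin{equation}\label{eq:kappa}
 \kappa(X)=\sup_{\alpha\in\omega^\omega}\ \inf_{x\in S_X}\norm{x}_\alpha.
\end{equation}

\subsection{Background results}

We use Mazur's theorem in the following form: a weakly null sequence has
convex combinations of arbitrarily small norm. We also need a standard
gliding hump lemma.

\begin{lemma}\label{lem:hump}
Let $W=(\sum_nF_n)_{\ell_1}$, where every $F_n$ is finite-dimensional.
Let $(u_k)$ be bounded in $W$, and let $\eta>0$. There are a subsequence
$(u_{k_j})$, integers $N_0<N_1<\cdots$, and a vector $u$ supported in
$[0,N_0)$ such that, with $I_j=[N_j,N_{j+1})$,
\begin{equation}\label{eq:hump}
 \norm{u_{k_j}-u-u_{k_j}1_{I_j}}<\eta\qquad(j\in\omega).
\end{equation}
Moreover, every convex combination of this subsequence satisfies
\begin{equation}\label{eq:hump-convex}
 \norm[\Big]{\sum_j\lambda_ju_{k_j}}\geq\sum_j\lambda_j\norm{u_{k_j}}-2\eta.
\end{equation}
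\end{lemma}

\begin{proof}
We may assume that $(u_k)$ converges coordinatewise to some $u^*\in W$.
Choose $N_0$ with $\norm{u^*1_{[N_0,\infty)}}<\eta/3$, and put
$u=u^*1_{[0,N_0)}$. Given $N_j$, choose $k_j$ beyond the earlier indices
with $\norm{(u_{k_j}-u^*)1_{[0,N_j)}}<\eta/3$. Then choose $N_{j+1}>N_j$
with $\norm{u_{k_j}1_{[N_{j+1},\infty)}}<\eta/3$. These three estimates
give \eqref{eq:hump}.

Put $u_j'=u+u_{k_j}1_{I_j}$. The sets $[0,N_0),I_0,I_1,\ldots$ are
disjoint, so
$\norm{\sum_j\lambda_ju_j'}=\sum_j\lambda_j\norm{u_j'}$. Now
\eqref{eq:hump-convex} follows from \eqref{eq:hump}.
\end{proof}

Subspaces of separable dual spaces have the Radon--Nikod\'ym property
\cite[Chapter~5]{bl}. This applies to $\ell_1$ and to all closed
subspaces of $Z$.

\begin{theorem}[{Consequence of \cite[Theorem~6.42]{bl}}]\label{thm:diff}
Every Lipschitz map from a separable Banach space into a space with the
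Radon--Nikod\'ym property is G\^ateaux differentiable at some point.
\end{theorem}

The derivative of a bi-Lipschitz map is a linear embedding. Thus a
separable Banach space embeds into $\ell_1$ if and only if it admits a
bi-Lipschitz embedding into $\ell_1$.

\subsection{Trees and Borel sets}

A \emph{tree} is a subset of $\omega^{<\omega}$ closed under initial
segments. It may be empty. The set $\Tr$ of trees is a compact subspace
of $2^{\omega^{<\omega}}$. A \emph{branch} of $T$ is a sequence
$b\in\omega^\omega$ with $b\restr n\in T$ for all $n$. Let $\IF$ be the
set of trees having a branch, and let $\WF=\Tr\setminus\IF$ be the set
of well-founded trees.

\begin{theorem}[{\cite[Theorem~27.1]{kechris}}]\label{thm:if}
The set $\IF$ is complete analytic. In particular, $\IF$ is not
coanalytic and $\WF$ is not analytic.
\end{theorem}

Complete separable metric spaces are coded by the space $\cF$ of
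nonempty closed subsets of $C[0,1]$. It carries the Effros Borel
structure, generated by the sets $\{F\mid F\cap O\neq\emptyset\}$ with
$O$ open. The set $\SB$ is Borel in $\cF$, and so is the set of members
of $\SB$ contained in a given closed subspace \cite{bossard}. We fix
isometric inclusions $Z\subseteq H\subseteq L_1\subseteq C[0,1]$.

\begin{lemma}\label{lem:analytic}
The set of pairs $(F,G)\in\cF^2$ such that $F$ admits a bi-Lipschitz
embedding into $G$ is analytic.
\end{lemma}

\begin{proof}
By \cite[Theorem~12.13]{kechris}, there are Borel maps
$d_n\colon\cF\to C[0,1]$ such that $\{d_n(F)\mid n\in\omega\}$ is a
dense subset of $F$. Since $G$ is complete, an embedding exists exactly
when there are an integer $D\geq1$ and points $g_n\in G$ with
\[
 D^{-1}\norm{d_n(F)-d_m(F)}\leq\norm{g_n-g_m}\leq D\norm{d_n(F)-d_m(F)}
\]
for all $n,m$. This condition is Borel in $(F,G,D,(g_n))$.
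\end{proof}

\section{A family of norms indexed by trees}\label{sec:trees}

Fix $\eps>0$. We construct subspaces $X_T$ of $Z$ for which
$\kappa(X_T)$ is positive exactly when $T$ has a branch.

\subsection{The space $X_T$ and its weights}

For a finite or infinite sequence $s$ of elements of $\omega$, put
\[
 M(s)=\Bigl\{\sum_{l\leq j}(s(l)+1)\Bigm| j<|s|\Bigr\}.
\]
This is a bijection from such sequences onto the subsets of
$\{1,2,\ldots\}$, and it preserves initial segments. For $T\in\Tr$, define
\[
 \cM_T=\{M(s)\mid s\in T\text{ or }|s|\leq1\}.
\]
The family $\cM_T$ contains all singletons $\{m\}$ with $m\geq1$. It is
closed under the operations $M\mapsto M\cap[1,N]$. Let
$\overline{\cM_T}$ be its closure in $2^\omega$.

\begin{lemma}\label{lem:closure}
We have
$\overline{\cM_T}=\cM_T\cup\{M(b)\mid b\text{ is a branch of }T\}$.
In particular, $\cM_T$ is compact when $T\in\WF$.
\end{lemma}

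\begin{proof}
A set $M\subseteq\{1,2,\ldots\}$ belongs to the closure exactly when
$M\cap[1,N]\in\cM_T$ for all $N$. For finite $M$, this means that
$M\in\cM_T$. For $M=M(b)$ with $b$ infinite, it means that
$b\restr n\in T$ for all $n\geq2$, that is, $b$ is a branch.
\end{proof}

For $M\subseteq\{1,2,\ldots\}$, define
\[
 C(M)=\{(i,t)\in\omega^2\mid i<m\leq t\text{ for some }m\in M\}.
\]
If $M$ is infinite and $\alpha(i)=\min\{m\in M\mid m>i\}$, then
\begin{equation}\label{eq:complement}
 P_{C(M)}=I-P_\alpha.
\end{equation}

Let $V$ be the set of nonzero finitely supported $v\in H$ such that
\[
 v(i,t)=0\quad(t\leq i),\qquad
 v(i,t)\in2^{-t}\mathbb Z\cap[0,1]\quad(i<t).
\]
This set is countably infinite. For each $N$, only finitely many of its
elements are supported in the columns $t\leq N$.

For $T\in\Tr$ and $v\in V$, define the weight
\begin{equation}\label{eq:weight}
 w_T(v)=\max_{M\in\cM_T}\norm{P_{C(M)}v}.
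\end{equation}
If $v$ is supported in the columns $t\leq N$, then
\begin{equation}\label{eq:local}
 P_{C(M)}v=P_{C(M\cap[1,N])}v.
\end{equation}
So only the finitely many $M\in\cM_T$ contained in $[1,N]$ matter in
\eqref{eq:weight}. Hence the maximum exists, and $T\mapsto w_T(v)$ is
locally constant. The weight is positive, because $(i,t)\in C(\{t\})$
whenever $i<t$.

Now put
\[
 x_v^T=\bigl(v,\ \eps^{-1}w_T(v)e_v\bigr)\in Z,\qquad
 X_T=\overline{\operatorname{span}}\{x_v^T\mid v\in V\}.
\]
For finitely supported scalars $(c_v)$, we have
\begin{equation}\label{eq:norm}
 \norm[\Big]{\sum_vc_vx_v^T}
 =\norm[\Big]{\sum_vc_vv}+\eps^{-1}\sum_v|c_v|\,w_T(v).
\end{equation}
In particular, the distance between distinct vectors $x_u^T$ and $x_v^T$
is $\eps^{-1}w_T(u)+\norm{u-v}+\eps^{-1}w_T(v)$, which has the form
\eqref{eq:ishiki}.

\subsection{Continuity and the value of $\kappa$}

The weights were chosen to give the following inequality.

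\begin{lemma}\label{lem:control}
For all $T\in\Tr$, $M\in\overline{\cM_T}$ and $(y,a)\in X_T$,
\[
 \norm{P_{C(M)}y}\leq\eps\norm{a}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:local}, we have $\norm{P_{C(M)}v}\leq w_T(v)$ for every
$v\in V$. If $(y,a)=\sum_vc_vx_v^T$ is a finite sum, then
\[
 \norm{P_{C(M)}y}\leq\sum_v|c_v|\,w_T(v)=\eps\norm{a}.
\]
The inequality passes to the closure.
\end{proof}

\begin{theorem}\label{thm:reduction}
The map $T\mapsto X_T$ from $\Tr$ to $\SB$ is Borel. If $T\in\IF$, then
$\kappa(X_T)\geq1/(1+\eps)$. If $T\in\WF$, then $\kappa(X_T)=0$.
\end{theorem}

\begin{proof}
The space $X_T$ meets an open set $O$ exactly when some finite rational
combination $\sum_vc_vx_v^T$ belongs to $O$. Each such combination
depends continuously on $T$. Thus $\{T\mid X_T\cap O\neq\emptyset\}$ is
open, and the map is Borel.

Let $b$ be a branch of $T$. The infinite set $M=M(b)$ belongs to
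$\overline{\cM_T}$. Choose $\alpha$ as in \eqref{eq:complement}. For
$(y,a)\in X_T$, Lemma~\ref{lem:control} gives
\[
 \norm{(y,a)}\leq\norm{P_\alpha y}+\norm{P_{C(M)}y}+\norm{a}
 \leq(1+\eps)\norm{(y,a)}_\alpha.
\]
Hence $\kappa(X_T)\geq1/(1+\eps)$.

Now let $T\in\WF$, and fix $\alpha\in\omega^\omega$ and $\eta>0$. Choose
integers $1=t_0<t_1<\cdots$ with $t_j\geq\alpha(t_{j-1})$ for all
$j\geq1$. Define $f_j\colon\cM_T\to\{0,1\}$ by
\[
 f_j(M)=1\quad\Longleftrightarrow\quad M\cap(t_{j-1},t_j]\neq\emptyset.
\]
These functions are continuous, and $\cM_T$ is compact by
Lemma~\ref{lem:closure}. Every $M\in\cM_T$ is finite, so $f_j\to0$
pointwise. By dominated convergence, $(f_j)$ is weakly null in the space
of continuous functions on $\cM_T$. Mazur's theorem provides a convex
combination with
\begin{equation}\label{eq:ptak}
 \sum_{j=1}^n\lambda_jf_j(M)<\eta\qquad(M\in\cM_T).
\end{equation}

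Put $\lambda_j'=2^{-t_j}\lfloor2^{t_j}\lambda_j\rfloor$ and
$v=\sum_{j=1}^n\lambda_j'e_{t_{j-1},t_j}$. The summands lie in distinct
rows, so
\[
 \norm{v}=\sum_{j=1}^n\lambda_j'\geq1-\sum_{j\geq1}2^{-t_j}\geq\frac12.
\]
In particular, $v\in V$. For the same reason,
$\norm{P_{C(M)}v}=\sum_j\lambda_j'f_j(M)$ for $M\in\cM_T$. Therefore
$w_T(v)<\eta$ by \eqref{eq:ptak}. The choice of the $t_j$ gives
$P_\alpha v=0$. Thus
\[
 \norm{x_v^T}\geq\frac12,\qquad\norm{x_v^T}_\alpha<\frac{\eta}{\eps}.
\]
Since $\eta$ and $\alpha$ were arbitrary, $\kappa(X_T)=0$.
\end{proof}

\section{The distortion formula}\label{sec:distortion}

The number $\kappa(X)$ refers only to coordinate projections. We show
that it governs all embeddings into $\ell_1$.

\begin{proposition}\label{prop:lower}
Let $X$ be a nonzero closed subspace of $Z$, and let $W$ be an
$\ell_1$-sum of finite-dimensional spaces. Suppose that a linear map
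$J\colon X\to W$ satisfies
\[
 \norm{x}\leq\norm{Jx}\leq D\norm{x}\qquad(x\in X).
\]
Then $D\kappa(X)\geq1$.
\end{proposition}

\begin{proof}
Since $X$ is separable, we may assume that $W$ has countably many
summands. Fix $\theta>\kappa(X)$. For $s\in\omega^{<\omega}$, put
\[
 A(s)=\{(i,t)\mid i\geq|s|\}\cup\{(i,t)\mid i<|s|,\ t<s(i)\},
\]
and define a seminorm by
$\norm{(y,a)}_s=\norm{P_{A(s)}y}+\norm{a}$. Call $s$ \emph{good} if, for
every $\eta>0$, there is $x\in B_X$ with
\begin{equation}\label{eq:good}
 \norm{Jx}>1-\eta,\qquad\norm{x}_s<\theta+\eta.
\end{equation}

We first show that every $\alpha\in\omega^\omega$ has a good initial
segment. By \eqref{eq:kappa}, there is $x=(y,a)\in S_X$ with
$\norm{x}_\alpha<\theta$. We have
\[
 \norm{x}_{\alpha\restr n}\leq\norm{x}_\alpha+\norm{Q_ny},
\]
and $\norm{Q_ny}\to0$. Hence $\norm{x}_{\alpha\restr n}<\theta$ for large
$n$. Since $\norm{Jx}\geq1$, the sequence $\alpha\restr n$ is good.

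Next, suppose that $s^\frown k$ is good for every $k\in\omega$. We show
that $s$ is good. Let $n=|s|$ and $\eta>0$. Choose $x_k=(y_k,a_k)\in B_X$
satisfying \eqref{eq:good} for $s^\frown k$. The set $A(s)$ is the
disjoint union of $A(s^\frown k)$ and $\{n\}\times[k,\infty)$. Put
$z_k=P_{\{n\}\times[k,\infty)}y_k$. Then
\begin{equation}\label{eq:split}
 \norm{x_k-(z_k,0)}_s=\norm{x_k}_{s^\frown k}<\theta+\eta.
\end{equation}
The sequence $(z_k)$ is bounded, lies in the single Hilbert row $n$, and
tends to zero coordinatewise. It is therefore weakly null.

Apply Lemma~\ref{lem:hump} to $(Jx_k)$ to obtain indices $(k_j)$. By
Mazur's theorem, some convex combination satisfies
$\norm{\sum_j\lambda_jz_{k_j}}<\eta$. Put
$x=\sum_j\lambda_jx_{k_j}\in B_X$. Then \eqref{eq:hump-convex} and
\eqref{eq:split} give
\[
 \norm{Jx}>1-3\eta,\qquad\norm{x}_s<\theta+2\eta.
\]
Since $\eta$ was arbitrary, $s$ is good.

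Thus every sequence that is not good has an immediate successor that is
not good. If the empty sequence were not good, we would obtain an
$\alpha$ with no good initial segment. Hence the empty sequence is good.
Its seminorm is the norm of $Z$, so \eqref{eq:good} gives
$1-\eta<D(\theta+\eta)$ for every $\eta>0$. Let $\eta\to0$ and
$\theta\to\kappa(X)$.
\end{proof}

\begin{corollary}\label{cor:formula}
Every nonzero closed subspace $X$ of $Z$ satisfies
$1/c_1(X)=\kappa(X)$.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:lower} gives $1/c_1(X)\leq\kappa(X)$. For the
reverse inequality, suppose that
$\gamma=\inf_{x\in S_X}\norm{x}_\alpha>0$. The map
$(y,a)\mapsto(P_\alpha y,a)$ embeds $X$, with distortion at most
$1/\gamma$, into
\[
 \Bigl(\sum_i\ell_2^{\alpha(i)}\Bigr)_{\ell_1}\oplus_1\ell_1(V).
\]
This space embeds into $\ell_1$ with distortion arbitrarily close to
$1$. Hence $\gamma\leq1/c_1(X)$. Take the supremum over $\alpha$.
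\end{proof}

Theorem~\ref{thm:formula} is the case $X\subseteq H\oplus\{0\}$ of this
corollary.

\section{The non-Borelness theorem}\label{sec:main}

We combine the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The family is Borel by Theorem~\ref{thm:reduction}. The same theorem and
Corollary~\ref{cor:formula} show that \ref{T1} implies \ref{T2}.
Clearly \ref{T2} implies \ref{T3}. By Theorem~\ref{thm:diff}, condition
\ref{T3} yields a linear embedding into $\ell_1$, and hence \ref{T4}.
Finally, \ref{T4} gives $\kappa(X_T)>0$ by Proposition~\ref{prop:lower}.
Then $T\notin\WF$ by Theorem~\ref{thm:reduction}, which is \ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The class \ref{A3} is analytic by Lemma~\ref{lem:analytic}. By
Theorem~\ref{thm:diff}, the classes \ref{A1} and \ref{A2} are its
intersections with Borel subsets of $\cF$, so they are analytic too.
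By Theorem~\ref{thm:family}, the inverse image of each class under the
Borel map $T\mapsto X_T$ is $\IF$. Now apply Theorem~\ref{thm:if}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no-criterion}]
For \ref{N1}, the set $\{T\mid X_T\in\mathcal P\}$ is coanalytic and
contains $\IF$. Since $\IF$ is not coanalytic, this set contains some
$T\in\WF$. The space $X_T$ does not embed into $\ell_1$.

For \ref{N2}, consider the set of $T$ such that $X_T$ contains a
bi-Lipschitz copy of some member of $\mathcal Q$. It is analytic by
Lemma~\ref{lem:analytic}, and it is contained in $\WF$ by
Theorem~\ref{thm:family}. Since $\WF$ is not analytic, some well-founded
tree lies outside this set.
\end{proof}

\section{The geometry of the spaces \texorpdfstring{$X_T$}{XT}}
\label{sec:geometry}

Fix $T\in\Tr$. We verify the three assertions of
Theorem~\ref{thm:geometry}. The last two use Lemma~\ref{lem:control} only
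for singletons, in the form
\begin{equation}\label{eq:singleton}
 \norm{P_{[0,m)\times[m,\infty)}\,y}\leq\eps\norm{a}
 \qquad\bigl((y,a)\in X_T,\ m\geq1\bigr).
\end{equation}

\subsection{Decompositions and the strong Schur property}

\begin{proof}[Proof of \ref{G1}]
The Radon--Nikod\'ym property is inherited from $Z$. Let $\pi_N$ be the
projection of $H$ onto the columns $t\leq N$. It maps $V$ into
$V\cup\{0\}$. Put $x_0^T=0$ and $w_T(0)=0$. By \eqref{eq:weight}, we have
$w_T(\pi_Nv)\leq w_T(v)$.

The vectors $x_v^T$, $v\in V$, are linearly independent. Define $S_N$ on
their span by $S_Nx_v^T=x_{\pi_Nv}^T$. By \eqref{eq:norm},
\[
 \norm[\Big]{S_N\sum_vc_vx_v^T}
 \leq\norm[\Big]{\pi_N\sum_vc_vv}+\eps^{-1}\sum_v|c_v|\,w_T(\pi_Nv)
 \leq\norm[\Big]{\sum_vc_vx_v^T}.
\]
Thus $S_N$ extends to a contraction on $X_T$. It has finite rank because
$\pi_N(V)$ is finite. Moreover, $S_NS_K=S_{\min\{N,K\}}$, and
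$S_Nx_v^T=x_v^T$ for large $N$. Hence the $S_N$ are the partial sum
projections of a monotone finite-dimensional decomposition.
\end{proof}

\begin{proof}[Proof of \ref{G2}]
Let $(x_k)$ be a $\delta$-separated sequence in $B_{X_T}$, and let
$\eta>0$. Passing to a subsequence, we assume that every scalar
coordinate of $x_k$ converges. Enumerate the blocks of $Z$ as
$E_0,E_1,\ldots$, and let $x_k(n)$ be the component of $x_k$ in $E_n$.

Apply Lemma~\ref{lem:hump} to the vectors $(\norm{x_k(n)})_n\in\ell_1$.
After relabelling, there are an integer $N_0$ and disjoint intervals
$I_k\subseteq[N_0,\infty)$ with
\begin{equation}\label{eq:outside}
 \sum_{n\geq N_0,\ n\notin I_k}\norm{x_k(n)}<\eta.
\end{equation}
Put $\sigma_k=\sum_{n\in I_k}\norm{x_k(n)}$. After passing to a further
subsequence, there is $\sigma\geq0$ with $|\sigma_k-\sigma|<\eta$ for all
$k$. Restricting to the blocks with $n\geq N_0$ and using
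\eqref{eq:outside}, we obtain
\begin{equation}\label{eq:lower-l1}
 \norm[\Big]{\sum_kc_kx_k}\geq\sum_k|c_k|(\sigma_k-\eta)
 \geq(\sigma-2\eta)\sum_k|c_k|.
\end{equation}

It remains to bound $\sigma$ from below. Choose $m\geq1$ larger than the
index of every row among $E_0,\ldots,E_{N_0-1}$. Let $F$ be the finite
set of coordinates consisting of $[0,m)^2$ and the axes of $\ell_1(V)$
among those blocks. Choose $k\neq l$ so large that the restriction of
$(y,a)=x_k-x_l$ to $F$ has norm less than $\eta$.

By \eqref{eq:outside}, the restriction of $(y,a)$ to the blocks with
$n\geq N_0$ has norm at most $2\sigma+4\eta$. Its restriction to the
union of these blocks and $F$ therefore has norm at most
$2\sigma+5\eta$. This union contains all coordinates of $a$, so
$\norm{a}\leq2\sigma+5\eta$. Every coordinate outside the union lies in
$[0,m)\times[m,\infty)$. Hence \eqref{eq:singleton} gives
\[
 \delta\leq\norm{(y,a)}\leq(1+\eps)(2\sigma+5\eta).
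\]
The constant in \eqref{eq:lower-l1} is thus at least
$\delta/(2(1+\eps))-5\eta$. For $C>2(1+\eps)$, this exceeds $\delta/C$
when $\eta$ is small enough.
\end{proof}

\subsection{Asymptotic convexity and an explicit example}

\begin{proof}[Proof of \ref{G3}]
Let $x\in S_{X_T}$ and $\eta>0$. Choose a finitely supported $x'\in Z$
with $\norm{x-x'}<\eta$. Its support lies in $[0,m)^2\cup V_0$ for some
$m\geq1$ and some finite $V_0\subseteq V$. Let $Y$ consist of the vectors
of $X_T$ that vanish on these coordinates. It is closed and has finite
codimension.

Let $z=(y,a)\in S_Y$. Then $y=Q_my+P_{[0,m)\times[m,\infty)}y$, so
\eqref{eq:singleton} gives
\[
 1=\norm{z}\leq(1+\eps)\bigl(\norm{Q_my}+\norm{a}\bigr).
\]
The vectors $x'$ and $z$ have disjoint supports, and $x'$ and $(Q_my,a)$
lie in disjoint sets of blocks. By monotonicity of the norm,
\[
 \norm{x'+\tau z}\geq\norm{x'}+\tau\bigl(\norm{Q_my}+\norm{a}\bigr)
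 \geq1-\eta+\frac{\tau}{1+\eps}.
\]
Therefore $\norm{x+\tau z}\geq1-2\eta+\tau/(1+\eps)$ for all $z\in S_Y$.
Since $x$ and $\eta$ were arbitrary, \ref{G3} follows.
\end{proof}

Any well-founded tree now gives the final assertion of
Theorem~\ref{thm:geometry}. The empty tree gives an explicit example.

\begin{corollary}\label{cor:example}
For $\eps>0$, the closed span in $H\oplus_1\ell_1(V)$ of the vectors
\[
 \Bigl(v,\ \eps^{-1}\max_{m\geq1}
 \norm{P_{[0,m)\times[m,\infty)}\,v}\;e_v\Bigr)\qquad(v\in V)
\]
is isometric to a subspace of $L_1$ and satisfies \ref{G1}--\ref{G3}.
It does not embed into any $\ell_1$-sum of finite-dimensional spaces,
and it admits no bi-Lipschitz embedding into $\ell_1$.
\end{corollary}

\begin{proof}
This space is $X_\emptyset$. Apply Theorem~\ref{thm:family} and
\ref{G1}--\ref{G3}.
\end{proof}

\begin{remark}
Our results concern embeddings into $\ell_1$. They do not decide whether
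the class of spaces isomorphic to $\ell_1$ itself is Borel.
\end{remark}

\end{document}
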